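\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stokes resolvent estimates on Lipschitz domains]{Stokes Resolvent Estimates for Bounded Functions on Lipschitz Domains in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Analytic semigroups, resolvent estimates, Lipschitz domains, convex domains}

\begin{abstract}
The Stokes operator is known to generate an analytic semigroup on bounded solenoidal fields in a bounded domain $\Omega\subset\R^n$ if $\partial\Omega$ is $C^1$, or if $\partial\Omega$ is Lipschitz and $n\le 3$. We prove the underlying $L^\infty$-resolvent estimate in every dimension for bounded and exterior Lipschitz domains which are close to a cone at most scales. This class contains all bounded convex domains, all Lipschitz polyhedra and all bounded or exterior $C^1$-domains. We then show that the estimate is false for general Lipschitz domains. For each $n\ge 36$ there is a bounded Lipschitz domain in which a smooth, compactly supported, solenoidal force produces a velocity that is unbounded, and not even in $L^p$ for large $p$. The construction rests on the observation that in dimensions $35$ and higher the Stokes flow past an ellipsoid can be faster than the flow at infinity.
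\end{abstract}

\maketitle

\section{Introduction and main results}

Resolvent estimates for the Stokes equations lead to the analyticity of the Stokes semigroup and so to the local theory of the Navier--Stokes equations. For the supremum norm they are delicate, since the pressure cannot be removed by a bounded projection. This paper asks how rough the boundary of a domain $\Omega\subset\R^n$, $n\geq 2$, may be if such an estimate is to hold for the problem
\begin{align*}
\lambda v-\Delta v+\nabla q&=f\quad\text{in }\Omega,\tag{1.1}\\
\dv v&=0\quad\text{in }\Omega,\tag{1.2}\\
v&=0\quad\text{on }\partial\Omega,\tag{1.3}
\end{align*}
with a bounded solenoidal force $f$.

Analyticity in $L^\infty$-type spaces was proved for bounded and exterior $C^3$-domains by Abe and Giga \cite{AG1}, \cite{AG2}. Abe, Giga and Hieber \cite{AGH} obtained the resolvent estimate directly, for strictly admissible, uniformly $C^2$-domains. Geng and Shen \cite{GS} reached bounded and exterior domains which are $C^1$ if $n\ge3$ and Lipschitz if $n=2$. Recently Shen \cite{Sh2} settled bounded Lipschitz domains in $\R^3$. He also explained that the counterexample of Deuring \cite{De} concerns forces which are not solenoidal. For Lipschitz domains with $n\ge4$, the $L^p$-estimate is known when $|1/p-1/2|<1/(2n)+\eps$ \cite{Sh1}, and the question of the true range is left open in \cite{Sh2}. In particular, it was not known whether the case $p=\infty$ holds for all bounded Lipschitz domains. We prove that it holds under a mild geometric condition, and that it fails in general.

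Throughout, $\Omega$ is a bounded or exterior Lipschitz domain. Thus $\partial\Omega$ is compact, and near each boundary point $\Omega$ is the region above a Lipschitz graph. We write $B_{x}(r)$ for an open ball, $B(r)=B_0(r)$, $\Omega_{x,r}=\Omega\cap B_x(r)$ and $d_\Omega(x)=\dist(x,\partial\Omega)$. The closures of $C^\infty_{c,\sigma}(\Omega)$ in $L^p$, $p<\infty$, and in $L^\infty$ are $L^p_\sigma(\Omega)$ and $C_{0,\sigma}(\Omega)$. For bounded $\Omega$, the usual space $L^\infty_\sigma(\Omega)$ equals $L^2_\sigma\cap L^\infty$. Let $\Sigma_{\vartheta,\delta}=\{\lambda\in\C : |\arg\lambda|<\vartheta,\ |\lambda|>\delta\}$. By \emph{the solution} $v=R(\lambda)f$ of (1.1)--(1.3) we mean the weak solution in $H^1_0(\Omega)$ given by the Lax--Milgram theorem. We extend it by zero to $\R^n$. Its pressure belongs to $L^2_{\rm loc}(\bar\Omega)$. The estimate in question is
\begin{equation*}
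|\lambda|\,\|v\|_{L^\infty(\Omega)}+|\lambda|^{1-\alpha/2}[v]_{C^\alpha(\bar\Omega)}\le C\|f\|_{L^\infty(\Omega)},\tag{1.4}
\end{equation*}
where $[\,\cdot\,]_{C^\alpha}$ is the H\"older seminorm.

We measure the distance of $\Omega$ from a cone with vertex $x_0\in\partial\Omega$ by
\[
\beta(x_0,r)=\inf_{\mathcal C}\ r^{-n}\bigl|B_{x_0}(r)\cap\bigl(\Omega\,\triangle\,(x_0+\mathcal C)\bigr)\bigr|,
\]
where $\mathcal C$ runs over the measurable sets with $t\mathcal C=\mathcal C$ for all $t>0$. We call $\Omega$ \emph{almost conical} if for each $\eps>0$ there is $N_\eps$ such that
\begin{equation*}
\#\{j\in\mathbf Z : k\le j<k+l,\ \beta(x_0,2^{-j})>\eps\}\le N_\eps+\eps l\tag{1.5}
\end{equation*}
for all $x_0\in\partial\Omega$ and all integers $k,l\ge0$. No smallness of the Lipschitz constant is required. The condition holds if the boundary is locally the graph of $h_0+h_1-h_2$ with $h_0\in C^1$ and $h_1,h_2$ convex (Proposition A.1). This covers $C^1$-domains, convex domains and Lipschitz polyhedra.

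Our main results are the following three theorems.

\begin{thm}
Let $\Omega$ be an almost conical, bounded or exterior Lipschitz domain in $\R^n$, $n\ge2$, and let $\vartheta\in(\pi/2,\pi)$. There are constants $\alpha\in(0,1)$, $\delta$ and $C$ such that (1.4) holds for all $f\in L^2_\sigma(\Omega)\cap L^\infty(\Omega)$ and $\lambda\in\Sigma_{\vartheta,\delta}$. If $\Omega$ is bounded, one may take $\delta=0$.
\end{thm}

\begin{thm}
For $\Omega$ as in Theorem 1.1, the Stokes operator generates a $C_0$-analytic semigroup of angle $\pi/2$ on $C_{0,\sigma}(\Omega)$. If $\Omega$ is bounded, it also generates a bounded (non-$C_0$-)analytic semigroup of angle $\pi/2$ on $L^\infty_\sigma(\Omega)$.
\end{thm}

The hypothesis (1.5) cannot be dropped.

\begin{thm}
Let $n\ge36$. There are a bounded Lipschitz domain $\Omega\subset\R^n$ and $p_0<\infty$ with the following property. For each $\lambda$ with $\re\lambda\ge0$ there is $f\in C^\infty_{c,\sigma}(\Omega)$ such that the solution of (1.1)--(1.3) belongs to no $L^p(\Omega)$ with $p_0<p\le\infty$.
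\end{thm}

\begin{rems}
(i) By the Laplace transform, the Stokes semigroup of the domain in Theorem 1.3 does not restrict to an exponentially bounded semigroup, analytic or not, on $C_{0,\sigma}$, on $L^\infty_\sigma$, or on $L^p_\sigma$ with $p>p_0$.

\noindent
(ii) The value $\lambda=0$ is allowed. Hence a finite energy solution of the homogeneous stationary Stokes equations can be unbounded near a Lipschitz boundary on which it vanishes.

\noindent
(iii) For $4\le n\le35$ we do not decide whether (1.4) holds in every bounded Lipschitz domain, and we do not claim that $36$ is optimal. However, the averaged estimate
\begin{equation*}
|\lambda|\,\|v\|_{L^2(\Omega_{x,t})}+|\lambda|^{1/2}\|\nabla v\|_{L^2(\Omega_{x,t})}\le Ct^{n/2}\|f\|_{L^\infty(\Omega)},\qquad t=|\lambda|^{-1/2},\quad x\in\bar\Omega,\tag{1.6}
\end{equation*}
holds without (1.5) in all dimensions (Proposition 2.3). So the only obstruction to (1.4) is local regularity at the boundary.
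\end{rems}

We outline the argument in three steps and indicate its sources.

\medskip\noindent
(i) (Scales above $|\lambda|^{-1/2}$) We localize on balls of radius $N|\lambda|^{-1/2}$ and absorb the errors for large $N$, as in \cite{AGH}. As in \cite{GS}, the pressure is estimated only on average at these scales, through a Neumann problem. We measure the solution itself in $L^2$ on the large balls. Then the energy inequality replaces the $L^p$-theory of the Stokes system, and (1.6) follows with no restriction on $n$.

\medskip\noindent
(ii) (Scales below $|\lambda|^{-1/2}$) Stationary solutions in a cone decay at the vertex. The spectral fact behind this is due to Kozlov, Maz'ya and Schwab \cite{KMS} for $n=3$ and to Dindo\v s and Maz'ya \cite{DM} in general. We include a proof of the form we need. By compactness, the decay persists at each scale at which $\Omega$ is close to a cone. The other scales are counted by (1.5), in the spirit of quantitative stratification \cite{CN}.

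\medskip\noindent
(iii) (Amplification) Oberbeck's formula \cite{Ob} for the flow past an ellipsoid shows that in $\R^m$, $m\ge35$, the speed can exceed the speed at infinity. We place rotated copies of such an ellipsoid at the scales $\theta^k$ and turn them into steep peaks of a Lipschitz graph in $\R^{m+1}$. Each peak multiplies the velocity by a factor larger than one. The closest result known to us is that of Li \cite{Li}, who obtains unbounded solutions of polyharmonic Dirichlet problems from a compact set whose capacitary potential exceeds $2$. Our passage from an overshoot to an unbounded solution is of the same kind. Here the overshoot comes from the anisotropy of the drag, and we must also control the pressure and keep the boundary Lipschitz.

\medskip
Sections 2, 3 and 4 carry out these three steps. Appendix A verifies (1.5) for the examples named above.

\section{Pressure estimates in Lipschitz domains}

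In this section we prove (1.6). Condition (1.5) is not used.

\subsection{The Neumann problem near the boundary}

We fix $r_0>0$ and $C_0\ge 4$ as follows. For $x_0\in\partial\Omega$, the set $\Omega$ is a region above a Lipschitz graph in $B_{x_0}(C_0r_0)$. For $x_0\in\bar\Omega$ and $r\le r_0$, there is a domain between $\Omega_{x_0,r}$ and $\Omega_{x_0,C_0r}$ which is star-shaped with respect to a ball of radius $r/C_0$. The Poincar\'e inequality and Bogovski\u\i's solution of the divergence equation \cite[III.3]{Ga} on this domain give
\begin{align*}
\inf_{c\in\C}\|\psi-c\|_{L^2(\Omega_{x_0,r})}&\le Cr\|\nabla\psi\|_{L^2(\Omega_{x_0,C_0r})},\tag{2.1}\\
\inf_{c\in\C}\|q-c\|_{L^2(\Omega_{x_0,r})}&\le C\bigl\||F|+r|g|\bigr\|_{L^2(\Omega_{x_0,C_0r})}\quad\text{if }\nabla q=\dv F+g.\tag{2.2}
\end{align*}
Next let $w\in H^1(\Omega_{x_0,R})$ be harmonic, with vanishing Neumann data on $\partial\Omega\cap B_{x_0}(R)$. After flattening and even reflection, the De Giorgi--Nash theorem gives $\gamma>0$ such that, for $C_0$ large enough,
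\begin{equation*}
\osc_{\Omega_{x_0,r}}w\le C(r/R)^\gamma R^{1-n/2}\|\nabla w\|_{L^2(\Omega_{x_0,R})},\qquad C_0r\le R\le r_0.\tag{2.3}
\end{equation*}
Constants may depend on $\operatorname{diam}(\partial\Omega)/r_0$. They are unchanged if $\Omega$ and $r_0$ are dilated together.

The next lemma is a Rellich-type estimate. Its proof is a variant of the translation method of Savar\'e \cite{Sa}.

\begin{lem}
Let $\phi$ and $g$ be real, with $\nabla\phi,g\in L^2(\Omega)$. Assume that $\int_\Omega\nabla\phi\cdot\nabla\psi=\int_\Omega g\psi$ for all $\psi\in H^1(\Omega)$ with bounded support. Then, for $y\in\partial\Omega$, $R\le r_0$ and $\ell>0$,
\[
\int_{\Omega_{y,R}\cap\{d_\Omega<\ell\}}|\nabla\phi|^2\le C\frac{\ell}{R}\int_{\Omega_{y,2R}}\bigl(|\nabla\phi|^2+R^2g^2\bigr).
\]
\end{lem}

\begin{proof}
We may assume that $\ell/R$ is small. Write $G=\Omega_{y,2R}=B_y(2R)\cap\{x_n>h(x')\}$. On the set $G'=\Omega_{y,R}\cap\{d_\Omega<\ell\}$ we have $x_n-h(x')<\tau$ with $\tau=C\ell$. Take $0\le\chi\in C^\infty_c(B_y(2R))$ with $\chi=1$ on $B_y(3R/2)$ and $|\nabla\chi|\le C/R$. The map $\Theta(x)=x+\tau\chi(x)e_n$ is a diffeomorphism of $B_y(2R)$. It satisfies $|\nabla\Theta-I|\le C\ell/R$ and $\Theta(G)\subset G\setminus G'$. Integration along vertical segments gives $\|\phi\circ\Theta-\phi\|_{L^2(G)}\le C\ell\|\nabla\phi\|_{L^2(G)}$.

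The function $\phi$ minimizes $\int_G(\frac12|\nabla\psi|^2-g\psi)$ among the functions $\psi$ which agree with it near $\partial B_y(2R)$. Comparing with $\phi\circ\Theta$, we find
\[
\int_G|\nabla\phi|^2\le\Bigl(1+\frac{C\ell}{R}\Bigr)\int_{G\setminus G'}|\nabla\phi|^2+C\ell\|g\|_{L^2(G)}\|\nabla\phi\|_{L^2(G)}.
\]
This implies the assertion.
\end{proof}

\subsection{Uniformly local energy estimates}

Let $(v,q)$ be the solution for $f\in L^2_\sigma\cap L^\infty$. Put
\[
E=|v|+|\nabla v|+|f|,\qquad M_N=\sup_{x\in\bar\Omega}N^{-n/2}\|E\|_{L^2(\Omega_{x,N})}<\infty.
\]

\begin{lem}
Let $|\lambda|=1$ and $6\le N\le r_0/4$. Then, for all $x_0\in\bar\Omega$,
\begin{equation*}
\inf_{c\in\C}\|q-c\|_{L^2(\Omega_{x_0,2N})}\le CN^{(n+1)/2}M_N.\tag{2.4}
\end{equation*}
\end{lem}

\begin{proof}
Let $g$ be a real function supported in $\Omega_{x_0,2N}$ with mean zero and $\|g\|_{L^2}=1$. It suffices to bound $\int qg$. By (2.1) there is $\phi$ with $\|\nabla\phi\|_{L^2(\Omega)}\le CN$ such that $\int\nabla\phi\cdot\nabla\psi=\int g\psi$ whenever $\nabla\psi\in L^2(\Omega)$. We claim that
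\begin{equation*}
\|\nabla\phi\|_{L^2(\Omega\setminus B_{x_0}(R))}\le CN(N/R)^{n/2-1+\gamma},\qquad N\le R\le r_0.\tag{2.5}
\end{equation*}
We may assume $R\ge2C_0N$. Let $F\in L^2(\Omega)$ vanish in $B_{x_0}(R)$, and let $\nabla w$ be its orthogonal projection onto the gradients. Then (2.3) applies to $w$, and
\[
\Bigl|\int F\cdot\nabla\phi\Bigr|=\Bigl|\int gw\Bigr|\le CN^{n/2}(N/R)^\gamma R^{1-n/2}\|F\|_{L^2}.
\]
This proves (2.5).

Let $\{y_i\}$ be a maximal $1$-separated subset of $\partial\Omega$. Take $\zeta_i\in C_c^\infty(B_{y_i}(3))$ with $|\zeta_i|+|\nabla\zeta_i|\le C$ such that $\eta=1-\sum\zeta_i$ vanishes near $\partial\Omega$. By interior regularity $\eta\nabla\phi\in H^1_0(\Omega)$. Its divergence $\nabla\eta\cdot\nabla\phi-\eta g$ has bounded support and mean zero. So $\eta\nabla\phi$ is the sum of a solenoidal $H^1_0$-field and one with bounded support, and it is an admissible test function in (1.1) also for exterior domains. We use the identities
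\[
\int(f-\lambda v)\cdot\nabla\phi=0,\qquad\int(\zeta_ig-\nabla\zeta_i\cdot\nabla\phi)=0,
\]
and $\Delta v_j=\partial_k(\partial_kv_j-\partial_jv_k)$, with summation over repeated indices. The second derivatives of $\phi$ cancel by antisymmetry. For arbitrary constants $q_i$ we obtain
\begin{align*}
\int qg={}&\sum_i\int(q-q_i)(\zeta_ig-\nabla\zeta_i\cdot\nabla\phi)\\
&-\int(1-\eta)(f-\lambda v)\cdot\nabla\phi-\int(\partial_kv_j-\partial_jv_k)\,\partial_k\eta\,\partial_j\phi.
\end{align*}
Choosing $q_i$ by (2.2), we get
\begin{equation*}
\Bigl|\int qg\Bigr|\le C\sum_i\|E\|_{L^2(\Omega_{y_i,3C_0})}\bigl\||g|+|\nabla\phi|\bigr\|_{L^2(\Omega_{y_i,3})}.\tag{2.6}
\end{equation*}

Let $R_k=2^kN$, and let $k_*$ be the largest $k$ with $R_k\le r_0$. We group the indices according to $\rho_i=|y_i-x_0|$. Put $I_0=\{i:\rho_i<16N\}$, $I_k=\{i:8R_k\le\rho_i<16R_k\}$ for $0<k<k_*$, and $I_{k_*}=\{i:\rho_i\ge8R_{k_*}\}$. The points $y_i$, $i\in I_k$, lie in a part of $\partial\Omega$ of diameter at most $CR_k$. This part is covered by $C(R_k/N)^{n-1}$ balls of radius $N$, so that
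\[
\sum_{i\in I_k}\|E\|^2_{L^2(\Omega_{y_i,3C_0})}\le C2^{k(n-1)}N^nM_N^2.
\]
The balls $B_{y_i}(3)$, $i\in I_k$, are covered by boundedly many balls $B_{y_j}(R_k)$ with $j\in I_k$. For $k\ge1$ the doubles of these balls avoid $B_{x_0}(R_k)$, and hence the support of $g$. Lemma 2.1 with $\ell=3$ and (2.5) give, for all $k\ge 0$,
\[
\sum_{i\in I_k}\bigl\||g|+|\nabla\phi|\bigr\|^2_{L^2(\Omega_{y_i,3})}\le CN2^{-k(n-1+2\gamma)}.
\]
Thus $I_k$ contributes at most $C2^{-k\gamma}N^{(n+1)/2}M_N$ to (2.6). Summing over $k$ proves (2.4).
\end{proof}

\begin{prop}
Let $\Omega$ be any bounded or exterior Lipschitz domain in $\R^n$, $n\ge2$, and let $\vartheta\in(\pi/2,\pi)$. There are $\delta$ and $C$ such that (1.6) holds for $f\in L^2_\sigma\cap L^\infty$ and $\lambda\in\Sigma_{\vartheta,\delta}$.
\end{prop}

\begin{proof}
We dilate so that $|\lambda|=1$. This multiplies $r_0$ by a factor larger than $\delta^{1/2}$. Take $\chi\in C^\infty_c(B_{x_0}(2N))$ with $0\le\chi\le1$, $\chi=1$ on $B_{x_0}(N)$ and $|\nabla\chi|\le C/N$. We test (1.1) with $\chi^2\bar v$ and use $|\lambda a+b|\ge c_\vartheta(a+b)$ for $a,b\ge0$. For every constant $c$, Young's inequality gives
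\[
\int\chi^2(|v|^2+|\nabla v|^2)\le C\int_{\Omega_{x_0,2N}}\bigl(|f|^2+N^{-2}|v|^2+N^{-2}|q-c|^2\bigr).
\]
By Lemma 2.2, $M_N^2\le C\|f\|_\infty^2+CN^{-1}M_N^2$ with $C$ independent of $N$. We fix $N\ge\max\{6,2C\}$, and then $\delta$ so large that the lemma applies. It follows that $M_N\le C\|f\|_\infty$, which implies (1.6).
\end{proof}

\section{A priori estimates in almost conical domains}

We now pass from (1.6) to (1.4). For a given center $x_0$ we write
\[
D(r)=r^{1-n/2}\|\nabla v\|_{L^2(B_{x_0}(r))}.
\]

\subsection{Solutions in a cone}

\begin{lem}
Let $\mathcal C=\{x_n>h(x')\}$, where $h$ is Lipschitz and positively homogeneous of degree one. Let $(v,q)\in H^1\times L^2$ satisfy $-\Delta v+\nabla q=0$ and $\dv v=0$ in $\mathcal C\cap B(1)$, with $v=0$ on $\partial\mathcal C\cap B(1)$. Then $D(r)\to0$ as $r\to0$, for $x_0=0$.
\end{lem}

\begin{proof}
We first study the problem on the cross-section $G=\mathcal C\cap S^{n-1}$; compare \cite{KMS}, \cite{DM}. Write $x=r\omega$. For $U\in H^1_0(G;\C^n)$, let $\nabla_SU$ be the spherical gradient of its Cartesian components. Put $\dv_SU=\operatorname{tr}\nabla_SU$ and $\varphi=\omega\cdot U$. Let $z=\sigma+i\tau$ lie in the strip
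\begin{equation*}
-(n-2)/2-\nu<\sigma<\nu,\tag{3.1}
\end{equation*}
where $\nu\in(0,1/2)$ will be small. We set $z^*=2-n-z$, $b=\sigma+(n-2)/2$ and
\[
V_z=\{U:\dv_SU+z\varphi=0\},\qquad a_z(U,W)=\int_G(\nabla_SU:\nabla_SW+zz^*U\cdot W).
\]
Thus $U\in V_z$ means that $r^zU$ is solenoidal. For the tangential part $T=U-\varphi\omega$ this condition reads $\dv_ST=-(z+n-1)\varphi$. Hence $V_z$ and $V_{z^*}$ are parametrized, holomorphically in $z$, by the fixed Hilbert space of tangential fields $T\in H^1_0(G)$ with $\dv_ST\in H^1_0(G)$. Moreover, $\varphi$ has mean zero on the sphere, so that $\|\nabla_S\varphi\|^2\ge(n-1)\|\varphi\|^2$. Here and below $\|\cdot\|$ is the norm of $L^2(G)$.

Let $U\in V_z$. The element of $V_{z^*}$ with tangential part $\bar T$ is
\[
W=\bar U+\frac{2b}{1-z}\,\bar\varphi\,\omega.
\]
From $\sum_i\omega_i\nabla_SU_i=\nabla_S\varphi-T$ and an integration by parts we get
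\[
\int_G\nabla_SU:\nabla_S(\bar\varphi\omega)=\|\nabla_S\varphi\|^2-(2z+n-1)\|\varphi\|^2.
\]
Therefore $Z=(1-z)a_z(U,W)$ equals
\[
(1-z)\bigl(\|\nabla_SU\|^2+zz^*\|U\|^2\bigr)+2b\bigl(\|\nabla_S\varphi\|^2-(z+1)(z+n-1)\|\varphi\|^2\bigr).
\]
With $\rho=-\sigma(\sigma+n-2)$ we have $zz^*=\tau^2+\rho-2ib\tau$, and so
\begin{align*}
\im Z={}&-\tau\Bigl(\|\nabla_SU\|^2+\bigl(\tau^2+\rho+2b(1-\sigma)\bigr)\|U\|^2+2b(2\sigma+n)\|\varphi\|^2\Bigr),\\
\re Z={}&(1-\sigma)\bigl(\|\nabla_SU\|^2+(\tau^2+\rho)\|U\|^2\bigr)-2b\tau^2\|U\|^2\\
&+2b\Bigl(\|\nabla_S\varphi\|^2-(n-1)\|\varphi\|^2+\bigl(\tau^2-\sigma(\sigma+n)\bigr)\|\varphi\|^2\Bigr).
\end{align*}
Put $\|U\|_\tau^2=\|\nabla_SU\|^2+(1+\tau^2)\|U\|^2$. Since $G$ omits a spherical cap, $\|U\|\le C\|\nabla_SU\|$. For $-(n-2)/2\le\sigma\le0$ the numbers $b$, $\rho$, $2\sigma+n$ and $-\sigma(\sigma+n)$ are nonnegative. Hence
\[
|\im Z|\ge c|\tau|\,\|U\|_\tau^2,\qquad\re Z\ge(c-C\tau^2)\|U\|^2_\tau.
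\]
In the rest of (3.1) the constant $c$ is replaced by $c-C\nu$, which is positive for small $\nu$. We use the real part for small $|\tau|$ and the imaginary part otherwise. Throughout (3.1) this gives
\begin{equation*}
|a_z(U,W)|\ge c\|U\|_\tau^2,\qquad\|W\|_\tau\le C\|U\|_\tau.\tag{3.2}
\end{equation*}

We now localize $v$. Take $\chi\in C_c^\infty(B(3/4))$ with $\chi=1$ on $B(1/2)$. Solve $\dv w=\nabla\chi\cdot v$ with $w\in H^1_0(\mathcal C\cap\{1/4<|x|<1\})$. Then $u=\chi v-w\in H^1_0(\mathcal C)$ is solenoidal, and $-\Delta u+\nabla(\chi q)=\dv F+g$ with $F,g\in L^2$ supported in $\{1/4\le|x|\le1\}$. For $\sigma<-(n-2)/2$ the Mellin transform
\[
\hat u(z)=\int_0^\infty r^{-z}u(r\,\cdot)\,\frac{dr}r
\]
is holomorphic and lies in $V_z$. For these $z$ and $W\in V_{z^*}$, the solenoidal field $r^{z^*}W$ has finite energy near the vertex. Testing with it gives $a_z(\hat u(z),W)=L_z(W)$. The functional $L_z$ is formed from the Mellin transforms of $F$ and $g$, so it is entire in $z$. By Plancherel's theorem $|L_z(W)|\le k(z)\|W\|_\tau$, where $\int k(\sigma+i\tau)^2d\tau$ is bounded in (3.1).

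By (3.2) and the Lax--Milgram theorem, $\hat u$ extends holomorphically to (3.1) with $\|\hat u(z)\|_\tau\le Ck(z)$. The Paley--Wiener theorem, applied on the line $\sigma=0$, now shows that $\int|x|^{2-n}|\nabla u|^2dx<\infty$. Since $u=v$ in $B(1/4)$, the assertion follows.
\end{proof}

\subsection{Estimates near the boundary}

\begin{lem}
There is $\eps\in(0,1/2)$, depending only on $\Omega$, with the following property. Let $v$ be the solution of (1.1)--(1.3) with bounded $f$. Let $x_0\in\partial\Omega$ and $r\le r_0$ satisfy $\beta(x_0,r)\le\eps$ and $|\lambda|r^2\le\eps$. Then $\Phi(s)=D(s)+\eps^{-1}s^2\|f\|_\infty$ satisfies
\[
\Phi(2^{-i}r)\le\tfrac12\Phi(r)\quad\text{for some integer }1\le i\le\log_2(1/\eps).
\]
\end{lem}

\begin{proof}
Suppose that this fails for $\eps=1/j$, $j=3,4,\dots$. We normalize so that $x_0=0$, $r=1$, $\Phi_j(1)=1$, and the $j$-th domain is $\{x_n>h_j(x')\}$ in $B(1)$. Then $\lambda_j\to0$ and $\|f_j\|_\infty\to0$. For each fixed $i\ge1$ and large $j$ we have $D_j(2^{-i})\ge1/2-4^{-i}\ge1/4$.

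Along a subsequence, $h_j$ converges uniformly to a Lipschitz function $h$. The indicator function of $\{x_n>h\}$ is a limit in $L^1(B(1))$ of indicator functions of cones. Thus $h$ is positively homogeneous near $0$. Each $v_j$ vanishes on a fixed portion of $B(1)$, so the sequence is bounded in $H^1(B(1))$. By (2.2) the pressures, normalized and extended by zero, are bounded in $L^2(B')$, where $B'=B(1/C_0)$. A subsequence of $(v_j,q_j)$ converges weakly to a stationary solution $(v,q)$ in $B'\cap\{x_n>h\}$, with $v=0$ below the graph.

For $0\le\chi\in C_c^\infty(B')$, the test function $\chi\bar v_j$ gives
\begin{equation*}
\int\chi|\nabla v_j|^2=-\int\nabla v_j:(\bar v_j\otimes\nabla\chi)+\int q_j\,\bar v_j\cdot\nabla\chi+o(1).\tag{3.3}
\end{equation*}
The limit satisfies the same identity without the error term. Since $v_j\to v$ strongly in $L^2$, the right-hand sides converge. Hence $v_j\to v$ strongly in $H^1_{\rm loc}(B')$. So $v$ satisfies $D(2^{-i})\ge1/4$ for all large $i$, contrary to Lemma 3.1.
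\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem 1.1]
Let $\delta\ge\max\{1,r_0^{-2}\}$ be as in Proposition 2.3. Let $\lambda\in\Sigma_{\vartheta,\delta}$, $t=|\lambda|^{-1/2}$ and $x_0\in\partial\Omega$. With $\eps$ from Lemma 3.2, let $r$ be the largest dyadic radius with $r\le\eps^{1/2}t$, and put $L=\log_2(1/\eps)$. By (1.6), $\Phi(r)\le Ct^2\|f\|_\infty$.

We descend from $r$ towards $2^{-l}r$ through dyadic radii. At a radius where $\beta\le\eps$, Lemma 3.2 halves $\Phi$ and uses at most $L$ dyadic steps. At any other radius we take one step, which multiplies $\Phi$ by at most $2^{n/2}$. We stop at the last radius which is not smaller than $2^{-l}r$. By (1.5), for any $\eps'\le\eps$ the number $J$ of steps of the second kind is at most $N_{\eps'}+\eps'l$. The lemma is used at least $(l-J)/L-1$ times. Fixing $\eps'$ small, we obtain
\[
\Phi(2^{-l}r)\le C2^{nJ/2-(l-J)/L}\,\Phi(r)\le C2^{-\alpha l}\Phi(r),\qquad\alpha=\frac1{2L}.
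\]
Together with (1.6) and the Poincar\'e inequality, this gives
\begin{equation*}
s^{-n/2}\bigl\||v|+s|\nabla v|\bigr\|_{L^2(B_{x_0}(s))}\le C(s/t)^\alpha t^2\|f\|_\infty,\qquad s\le t.\tag{3.4}
\end{equation*}

Now let $x\in\Omega$ and $s(x)=\min\{d_\Omega(x),t/2\}$. Since $|\lambda|s^2\le1$, the interior $W^{2,p}$-estimates for the Stokes equations \cite[IV.4]{Ga} yield
\[
|v(x)|+s|\nabla v(x)|\le Cs^{-n/2}\bigl\||v|+s|\nabla v|\bigr\|_{L^2(B_x(s))}+Cs^2\|f\|_\infty\le C(s/t)^\alpha t^2\|f\|_\infty.
\]
The last step uses (3.4) if $d_\Omega(x)\le t/2$, and (1.6) otherwise. This bounds $\|v\|_\infty$. To estimate $v(x)-v(y)$, we integrate the gradient bound if $|x-y|\le s(x)/2$. Otherwise $s(x),s(y)\le3|x-y|$, and we use the bounds for $v(x)$ and $v(y)$. This proves (1.4).

If $\Omega$ is bounded and $|\lambda|\le\delta$, the energy and Poincar\'e inequalities give $\|v\|_{H^1}\le C\|f\|_\infty$. We use this in place of (1.6), with $t=\delta^{-1/2}$, and obtain $\|v\|_{C^\alpha}\le C\|f\|_\infty$. So (1.4) holds on all of $\Sigma_{\vartheta,0}$.
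\end{proof}

\begin{proof}[Proof of Theorem 1.2]
For $f\in L^2_\sigma\cap L^\infty$ the field $v=R(\lambda)f$ is continuous and solenoidal, and vanishes on $\partial\Omega$. In a bounded Lipschitz domain such a field belongs to $C_{0,\sigma}$ \cite[Lemma 6.3]{AG1}. In an exterior domain, $v\in L^2\cap C^\alpha$ tends to zero at infinity. A cut-off with a Bogovski\u\i\ correction on a large annulus then reduces the claim $v\in C_{0,\sigma}$ to the bounded case.

Thus $R(\lambda)$ extends to a pseudo-resolvent on $C_{0,\sigma}$ with $\|R(\lambda)\|\le C/|\lambda|$ on $\Sigma_{\vartheta,\delta}$. For $f\in C^\infty_{c,\sigma}$ we have $\lambda R(\lambda)f-f=R(\lambda)\Delta f\to0$ as $\lambda\to+\infty$. Hence $\lambda R(\lambda)\to I$ strongly, and $R(\lambda)$ is the resolvent of a densely defined operator. On $L^\infty_\sigma$ of a bounded domain, $R(\lambda)$ is injective because it is a restriction of the $L^2$-resolvent. Since $\vartheta<\pi$ is arbitrary, both assertions follow from (1.4).
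\end{proof}

\section{A Lipschitz domain with unbounded solutions}

In this section we prove Theorem 1.3. Let $m=n-1\ge35$, and write $x=(y,x_n)$ with $y\in\R^m$.

\subsection{Flow past an ellipsoid}

\begin{prop}
There is a closed ellipsoid $K\subset\R^m$, centered at a unit vector $y_*\perp e_2$ and contained in $\{|y-y_*|<1/16\}$, with the following property. There are stationary Stokes flows $U_a$ in $\Omega_0=(\R^m\setminus K)\times\R$, linear in $a\in\C^n$ and independent of $x_n$, such that $U_a=0$ on $\partial\Omega_0$, $U_a\to a$ as $|y|\to\infty$, $\nabla U_a\in L^2(\R^m\setminus K)$, and
\[
U_a(0)=QHa.
\]
Here $Q$ is an orthogonal matrix fixing $e_2$ and $e_n$, and $H$ is a real symmetric positive definite matrix with $\|H\|>1$.
\end{prop}

\begin{proof}
We start with $K'=\{\sum y_j^2/\ell_j^2\le1\}$ and recall Oberbeck's solution. Outside $K'$ define $s=s(y)\ge0$ by $\sum y_j^2/(\ell_j^2+s)=1$. Put
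\[
P(t)=\prod_{j=1}^m(\ell_j^2+t)^{-1/2},\qquad\phi=\int_{s}^\infty P(t)\,dt,\qquad\phi_j=\int_{s}^\infty\frac{P(t)}{\ell_j^2+t}\,dt.
\]
With $J=\sum y_k^2/(\ell_k^2+s)^2$ one has $\partial_js=2y_j/((\ell_j^2+s)J)$, $|\nabla s|^2=4/J$ and $\Delta s=-4P'(s)/(JP(s))$. It follows that $\phi$ and $y_j\phi_j$ are harmonic. Hence
\[
w_j=2\phi e_j-\nabla(y_j\phi)+\ell_j^2\nabla(y_j\phi_j)=(\phi+\ell_j^2\phi_j)e_j+\frac{sP(s)\,y_j}{\ell_j^2+s}\nabla s
\]
satisfies $\dv w_j=0$ and $\Delta w_j=-2\nabla\partial_j\phi$. On $\partial K'$ it equals $\mu_je_j$, where
\[
\mu_j=\int_0^\infty\Bigl(1+\frac{\ell_j^2}{\ell_j^2+t}\Bigr)P(t)\,dt.
\]
We define
\[
U_a=a-\sum_{j=1}^m\frac{a_j}{\mu_j}w_j-a_n\frac{\phi}{\phi|_{\partial K'}}e_n.
\]
Let $M=\operatorname{diag}(1/\mu_j)$. For $a\in\R^m$ and a unit vector $\omega\in\R^m$ we have, as $r\to\infty$,
\begin{equation*}
U_a(r\omega)=a-\frac{2r^{2-m}}{m-2}\bigl(Ma+(m-2)(\omega\cdot Ma)\,\omega+o(1)\bigr).\tag{4.1}
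\end{equation*}

Choose the semi-axes $(L,1,\dots,1,1/L)$. As $L\to\infty$, the function $LP(t)$ tends to $t^{-1/2}(1+t)^{1-m/2}$ and is dominated by it. Therefore $\mu_1/\mu_m\to2$. Put
\[
a=\frac{\sqrt{\mu_1}\,e_1+\sqrt{\mu_m}\,e_m}{\sqrt{\mu_1+\mu_m}},\qquad b=\frac{Ma}{|Ma|}=\frac{\sqrt{\mu_m}\,e_1+\sqrt{\mu_1}\,e_m}{\sqrt{\mu_1+\mu_m}},\qquad\omega=\frac{e_1-e_m}{\sqrt2}.
\]
Then $(\omega\cdot a)(\omega\cdot b)=-(1-a\cdot b)/2$, and so
\begin{equation*}
a\cdot b+(m-2)(\omega\cdot a)(\omega\cdot b)=\frac m2\Bigl(a\cdot b-\frac{m-2}{m}\Bigr).\tag{4.2}
\end{equation*}
Now $a\cdot b\to2\sqrt2/3$. Since $9800<9801$, we have $2\sqrt2/3<33/35\le(m-2)/m$. We fix $L$ so large that (4.2) is negative. By (4.1), $a\cdot U_a(r\omega)>1$ for all large $r$.

The real matrix $T$ given by $Tc=U_c(r\omega)$ thus has norm larger than one, and it is close to $I$ for large $r$. It commutes with the reflections in $x_2$ and in $x_n$. So in its polar decomposition $T=QH$ the factor $Q$ fixes $e_2$ and $e_n$. It remains to fix a large $r$ and to replace $K'$ by $K=(K'-r\omega)/r$.
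\end{proof}

\subsection{The domain}

We also regard $Q$ as acting on $\R^m$. Let $K_t=y_*+t(K-y_*)$, and let $\rho$ be the gauge function with $K_t=\{\rho\le t\}$. Let $0<\theta<1/64$. On the shell $1/4\le|y|\le1/(4\theta)$ we define
\[
h(y)=\begin{cases}
-\theta^{-1}-(\theta^{-2}-\theta^{-1})(4|y|-1)&\text{if }|y|\le1/2,\\
\theta^{-2}(1-\rho(y))&\text{if }y\in K_2,\\
-\theta^{-2}&\text{otherwise.}
\end{cases}
\]
The rules $h(\theta Qy)=\theta h(y)$ and $h(0)=0$ extend $h$ to a Lipschitz function on $\R^m$. The domain
\[
\Omega_\theta=\{x_n>h(y)\}
\]
is invariant under $x\mapsto\theta Qx$, and
\begin{equation*}
B(1/(4\theta))\setminus\Omega_\theta\subset\{|y|\le2\}.\tag{4.3}
\end{equation*}
As $\theta\to0$, each compact subset of $\Omega_0\setminus\{y=0\}$ eventually lies in $\Omega_\theta$. Each compact subset of the interior of $K\times\R$ eventually lies outside $\Omega_\theta$. In Lemmas 4.2--4.4 we allow $\theta=0$, with $1/(4\theta)=\infty$.

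The Lipschitz constant of $h$ is unbounded as $\theta\to0$. Nevertheless, the pressure estimate is uniform.

\begin{lem}
There is $C_1\ge1$, independent of $\theta$ and $r>0$, with the following property. If $q\in L^2$ satisfies $\nabla q=\dv F+g$ in $\Omega_\theta\cap B(C_1r)$, then
\[
\inf_{c\in\C}\|q-c\|_{L^2(\Omega_\theta\cap B(r))}\le C_1\bigl\||F|+r|g|\bigr\|_{L^2(\Omega_\theta\cap B(C_1r))}.
\]
\end{lem}

\begin{proof}
A bounded domain $G$ is a John domain with constant $c$ if each of its points is joined to a fixed center by a curve $\Gamma$, parametrized by arclength, with $\dist(\Gamma(t),\partial G)\ge ct$. In such a domain each $\psi\in L^2(G)$ with mean zero equals $\dv w$ for some $w\in H^1_0(G)$ with $\|\nabla w\|_{L^2}\le C(n,c)\|\psi\|_{L^2}$ \cite{ADM}, \cite{DRS}. By duality it suffices to find a John domain $G\subset\Omega_\theta\cap B(C_1r)$, with a uniform constant, which contains every $(y,s)\in\Omega_\theta\cap B(r)$ with $y\ne0$.

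Fix such a point and consider the slice $E_s=\{h\ge s\}\subset\R^m$, which does not contain $y$. It is the union of a central ball $Z$ and of closed convex sets $E_{s,k}$, $k\in\mathbf Z$. The ball $Z$ is empty, or is $\{0\}$, or has its radius in one of the intervals $[\theta^j/4,\theta^j/2]$. The set $E_{s,k}$ may be empty, and it lies in the ball $B_k$ with center $y_k=\theta^kQ^ky_*\perp e_2$ and radius $\theta^k/8$. For $\theta=0$ only $k=0$ occurs. We join $y$ to $4re_2$ by a path $\gamma$ in three parts.

(a) Suppose that $|y-y_k|<\theta^k/4$ for some $k$. Then $Z$ has radius at most $\theta^k/2$. We move straight away from the nearest point of $E_{s,k}$, in any direction if this set is empty, until the distance from $y_k$ is $\theta^k/4$. By convexity, the distance from $E_{s,k}$ grows at unit speed. If there is no such $k$, then $\dist(y,\bigcup B_k)\ge|y|/10$, and we move radially outwards by $|y|/20$. In both cases we reach a point $y'$ with $|y'|\le2|y|$ whose distance from $Z\cup\bigcup B_k$ is at least $|y'|/21$.

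(b) On the sphere of radius $|y'|$ about $0$, the points closer than $|y'|/21$ to $\bigcup B_k$ form at most one cap. This cap does not contain $|y'|e_2$. We go from $y'$ to $|y'|e_2$ on the sphere, outside the cap, by a path of length at most $2\pi|y'|$.

(c) We follow the ray through $e_2$ up to $4re_2$.

In arclength, $\dist(\gamma(t),E_s)\ge ct$ with an absolute constant $c\in(0,1)$. The length of $\gamma$ lies between $2r$ and $C_2r$. Put $\Gamma(t)=(\gamma(t),s+t)$. The ball of radius $ct$ about $\Gamma(t)$ lies above the level $s$, and its projection avoids $E_s$. So it is contained in $\Omega_\theta$. We continue $\Gamma$ vertically up to $(4re_2,(C_2+1)r)$. The same inclusion then holds along the whole curve, with a smaller $c$.

Take $\eps=\eps(y,s)\in(0,r)$ so small that the balls $B_{\Gamma(t)}(\max\{ct,\eps\})$ still lie in $\Omega_\theta$. Let $G$ be the union of these balls over all $t$ and all $(y,s)$. From a point of one such ball we go straight to its center and then follow $\Gamma$. This shows that $G$ is a John domain with a uniform constant.
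\end{proof}

\subsection{Estimates between two peaks}

We call $u\in H^1(B(r))$ a \emph{$\lambda$-solution in $B(r)$} if it is solenoidal, vanishes outside $\Omega_\theta$, and satisfies $\lambda u-\Delta u+\nabla q=0$ in $\Omega_\theta\cap B(r)$ with some $q\in L^2$. We put
\[
a(r)=\frac1{|B(r)|}\int_{B(r)}u,\qquad D(r)=r^{1-n/2}\|\nabla u\|_{L^2(B(r))}.
\]
All constants in this subsection are independent of $\theta$.

We shall need solenoidal truncations of constant vectors. For $a\in\C^n$ there is an antisymmetric matrix field $\Psi_a$, linear in $a$ and in $y$, with $\dv\Psi_a=a$. Indeed, for $a=e_i$ take $y_k(e_i\otimes e_k-e_k\otimes e_i)$ with some $k\le m$, $k\ne i$. Let $\zeta_\eps=\zeta(|y|/\eps)$, where $\zeta$ is smooth, $\zeta=0$ on $[0,2]$ and $\zeta=1$ on $[3,\infty)$. Then $a^\eps=\dv(\zeta_\eps\Psi_a)$ is solenoidal and vanishes for $|y|\le2\eps$. For $\eps\le 1$,
\begin{equation*}
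\|a^\eps-a\|_{H^1(B(2))}\le C\eps^{(m-2)/2}|a|\le C\eps|a|.\tag{4.4}
\end{equation*}

\begin{lem}
There are $\kappa\in(0,1/2)$, $\eps_0>0$ and $C$ with the following property. If $u$ is a $\lambda$-solution in $B(r)$, if $B(r)\setminus\Omega_\theta\subset\{|y|\le\eps r\}$, and if $|\lambda|r^2\le\eps\le\eps_0$, then
\[
D(\kappa r)\le\tfrac12D(r)+C\eps|a(r)|.
\]
\end{lem}

\begin{proof}
Let $B'=B(1/C_1)$. By interior regularity we can fix $\kappa<1/(2C_1)$ such that $D(\kappa)\le1/4$ for every stationary Stokes flow $w$ in the full ball $B'$ with $\|\nabla w\|_{L^2(B')}\le1$.

Suppose that the assertion fails for this $\kappa$. After rescaling to $r=1$ we find $\eps_j\to0$ and solutions $u_j$, with mean values $a_j$ over $B(1)$, such that $D_j(1)=1$ and $D_j(\kappa)>1/2+j\eps_j|a_j|$. In particular, $\eps_j|a_j|\to0$. By (4.4), $w_j=u_j-a_j^{\eps_j}$ is bounded in $H^1(B(1))$ and $\nabla w_j-\nabla u_j\to0$ in $L^2$. The field $w_j$ vanishes outside the rescaled domain. Inside, it satisfies
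\[
-\Delta w_j+\nabla q_j=\dv\nabla a_j^{\eps_j}-\lambda_ju_j,
\]
where $\nabla a_j^{\eps_j}$ and $\lambda_ju_j$ tend to zero in $L^2$. By Lemma 4.2 the pressures, normalized and extended by zero, are bounded in $L^2(B')$.

A weak limit $(w,q)\in H^1\times L^2$ is a stationary Stokes flow in $B'\setminus\{y=0\}$. The axis $\{y=0\}$ has capacity zero, so the equations hold in all of $B'$. As in (3.3), $w_j\to w$ strongly in $H^1_{\rm loc}(B')$. Hence $D(\kappa)\ge1/2$ for $w$, which contradicts the choice of $\kappa$.
\end{proof}

\begin{lem}
There are positive constants $R_0$, $\gamma$ and $C_3$ with the following property. Let $R_0\le r\le R\le1/(4\theta)$, and let $u$ be a $\lambda$-solution in $B(R)$ with $|\lambda|R^3\le1$. Then, with $A=|a(R)|+D(R)$,
\[
D(r)\le C_3\bigl((r/R)^\gamma D(R)+A/r\bigr),\qquad|a(r)-a(R)|\le C_3\bigl(D(R)+A/r\bigr).
\]
\end{lem}

\begin{proof}
Let $r_i=\kappa^iR$, $D_i=D(r_i)$ and $a_i=a(r_i)$, and take $R_0\ge2/\eps_0$. By (4.3), Lemma 4.3 applies with $\eps=2/r_i$ as long as $r_i\ge R_0$. With the Poincar\'e inequality we get
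\[
D_{i+1}\le\tfrac12D_i+C|a_i|/r_i,\qquad|a_{i+1}-a_i|\le CD_i.
\]
Put $A_l=\max_{i\le l}|a_i|$. Since $\sum_{i\le l}1/r_i\le2/r_l$, it follows that
\[
D_l\le2^{-l}D_0+CA_l/r_l,\qquad\max_{i\le l}|a_i-a_0|\le C(D_0+A_l/r_l).
\]
For $R_0$ large, the second inequality gives $A_l\le CA$. This proves the lemma for $r=r_l$, with $\kappa^\gamma=1/2$. For $r_{l+1}<r\le r_l$ we use $D(r)+|a(r)-a_l|\le CD_l$.
\end{proof}

\subsection{Amplification}

Let $\Lambda=\|H\|>1$, and let $\Pi$ be the orthogonal projection onto the eigenspace of $H$ for $\Lambda$. Put $\Lambda_0=\|H(I-\Pi)\|<\Lambda$. We fix $\Lambda_1>1$ and $\eta\in(0,1)$ such that
\begin{equation*}
\Lambda_0(1+C_3\eta)<\Lambda_1<\Lambda(1-C_3\eta).\tag{4.5}
\end{equation*}
From now on $R=\theta^{-1/2}$. We say that $u$ is \emph{aligned} if
\[
\Pi a(R)\ne0,\qquad|(I-\Pi)a(R)|\le|\Pi a(R)|,\qquad D(R)\le\eta|\Pi a(R)|.
\]
If $u$ is a $\lambda$-solution in $B(R)$, then $\tilde u(x)=Q^{-1}u(\theta Qx)$ is a $\theta^2\lambda$-solution in $B(R/\theta)$. We mark the quantities belonging to $\tilde u$ by a tilde.

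\begin{prop}
For all sufficiently small $\theta>0$ the following holds. If $u$ is an aligned $\lambda$-solution in $B(R)$ with $|\lambda|\le\theta^2$, then $\tilde u$ is aligned and $|\Pi\tilde a(R)|\ge\Lambda_1|\Pi a(R)|$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples $u_j$ with $\theta_j\to0$. We normalize so that $|\Pi a_j(R_j)|=1$, and we may assume $a_j(R_j)\to a_*$. By Lemmas 4.4 and 4.2, the $u_j$ are bounded in $H^1$ on each fixed ball, and their normalized pressures are bounded there in $L^2$. A subsequence converges weakly to a stationary Stokes flow $u$ in $\Omega_0\setminus\{y=0\}$ which vanishes on $K\times\R$. As before, the axis is removable and the convergence is strong in $H^1_{\rm loc}(\R^n)$.

We identify $u$. Passing to the limit in Lemma 4.4, we find
\[
D(r)\le C/r,\qquad|a(r)-a_*|\le C_3\eta+C/r\qquad(r\ge R_0).
\]
By the first bound and the Poincar\'e inequality, $a(r)$ has a limit $a_\infty$ as $r\to\infty$. By the second, $|a_\infty-a_*|\le C_3\eta$. For the difference $u-U_{a_\infty}$, both $a(r)$ and $D(r)$ tend to zero as $r\to\infty$. We apply Lemma 4.4 with $\theta=0$ to this difference and let the outer radius tend to infinity. This gives $u=U_{a_\infty}$.

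In particular, $u$ is smooth in $B(1/2)$ and $u(0)=QHa_\infty$. For fixed $s\le1/4$, the strong convergence yields
\[
\lim_{j\to\infty}\tilde D_j(s/\theta_j)=D(s)\le Cs,\qquad\lim_{j\to\infty}\tilde a_j(s/\theta_j)=Q^{-1}a(s)=Ha_\infty+O(s).
\]
We apply Lemma 4.4 to $\tilde u_j$ with outer radius $s/\theta_j$ and inner radius $R_j$. Letting $j\to\infty$ and then $s\to0$, we obtain
\[
\tilde D_j(R_j)\to0,\qquad\tilde a_j(R_j)\to Ha_\infty.
\]
By (4.5), $|(I-\Pi)Ha_\infty|<\Lambda_1<|\Pi Ha_\infty|$. So $u_j$ satisfies the conclusion for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
With $\theta$ small, to be fixed below, let
\[
\Omega=\{(y,x_n):|y|<2,\ h(y)<x_n<2\theta^{-2}\}.
\]
This is a bounded Lipschitz domain, and it agrees with $\Omega_\theta$ in $B(2)$. Let $\re\lambda\ge0$. We construct a force whose solution is aligned at some scale.

For $k\ge1$ consider the rescaled problem in $\Omega'=R^{-1}(\theta Q)^{-k}\Omega$ with parameter $\mu=R^2\theta^{2k}\lambda$. By (4.3), $B(2)\setminus\Omega'\subset\{|y|\le\eps\}$ with $\eps=2/R$. Take a unit vector $a$ with $\Pi a=a$, and $\chi\in C_c^\infty(B(2))$ with $\chi=1$ on $B(1)$. Put
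\[
u_0=\dv(\chi\Psi_a),\qquad u_\eps=\dv(\zeta_\eps\chi\Psi_a),\qquad f'=-\dv\bigl(\zeta_\eps\Delta(\chi\Psi_a)\bigr).
\]
Then $u_\eps,f'\in C^\infty_{c,\sigma}(\Omega')$, and in $B(1)$ we have $u_0=a$ and $f'=0$. As in (4.4), $\|u_\eps-u_0\|_{H^1}\le C\eps$. Moreover, $f'+\Delta u_0=\dv F$, where $F=(1-\zeta_\eps)\Delta(\chi\Psi_a)$ satisfies $\|F\|_{L^2}\le C\eps$.

Let $u$ be the solution in $\Omega'$ with parameter $\mu$ and force $f'$. Then $w=u-u_\eps$ satisfies
\[
\mu w-\Delta w+\nabla q=\dv\bigl(F+\nabla(u_\eps-u_0)\bigr)-\mu u_\eps.
\]
We test with $\bar w$, take real parts and use the Sobolev inequality in $\R^n$. This gives $\|\nabla w\|_{L^2}\le C(\eps+|\mu|)$, and hence
\[
\|u-a\|_{H^1(B(1))}\le C(\eps+|\mu|),
\]
with $C$ independent of $\theta$, $k$ and $\lambda$. Therefore $u(\cdot/R)$ is aligned once $\eps+|\mu|$ is below a fixed positive number. We fix $\theta$ so that Proposition 4.5 applies and $\eps=2\theta^{1/2}$ is less than half of this number. This choice does not depend on $\lambda$. For large $k$, the field $u(\cdot/R)$ is then an aligned $\theta^{2k}\lambda$-solution in $B(R)$ with $|\theta^{2k}\lambda|\le\theta^2$.

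Let $f\in C^\infty_{c,\sigma}(\Omega)$ and $v=R(\lambda)f$ correspond to $f'$ and $u$ in the original variables. Repeated use of Proposition 4.5 gives $c>0$ such that
\[
\frac1{|B(r_j)|}\int_{B(r_j)}|v|\ge c\Lambda_1^j,\qquad r_j=R\theta^{k+j},\quad j=0,1,2,\dots.
\]
If $v\in L^p(\Omega)$, the left-hand side is at most $C\theta^{-jn/p}$ by H\"older's inequality. This is impossible for $p>p_0=n\log(1/\theta)/\log\Lambda_1$.
\end{proof}

\appendix

\section{Examples of almost conical domains}

\begin{prop}
Let $\Omega$ be a bounded or exterior domain. Assume that near each boundary point it is the region above the graph of $h_0+h_1-h_2$, where $h_0$ is $C^1$ and $h_1,h_2$ are convex. Then $\Omega$ is almost conical, and (1.5) holds even without the term $\eps l$.
\end{prop}

\begin{proof}
By compactness we may work in finitely many charts in which $\nabla h_0$ is uniformly continuous and $h_1,h_2$ are Lipschitz. We may also disregard finitely many dyadic radii. Let $x_0\in\partial\Omega$ lie above $x_0'$. For $\omega\in S^{n-2}$ and $k=1,2$, the quotient
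\[
a_k(r,\omega)=\frac{h_k(x_0'+r\omega)-h_k(x_0')}{r}
\]
is bounded and nondecreasing in $r$. So is $A(r)=\int_{S^{n-2}}(a_1+a_2)(r,\omega)\,d\omega$. We compare $\Omega-x_0$ with the cone above the graph of
\[
s\omega\mapsto s\bigl(\nabla h_0(x_0')\cdot\omega+a_1(r,\omega)-a_2(r,\omega)\bigr).
\]
Treating $s\le2^{-i}r$ and $2^{-i}r\le s\le r$ separately, we find for each integer $i\ge1$ that
\[
\beta(x_0,r)\le o(1)+C2^{-in}+C\bigl(A(r)-A(2^{-i}r)\bigr),
\]
where $o(1)\to0$ as $r\to0$, uniformly in $x_0$. Given $\eps$, fix $i$ so that the first two terms sum to at most $\eps/2$ for small $r$. The sum of the last term over the dyadic radii telescopes and is at most $Ci$. Hence this term exceeds $\eps/2$ for at most $2Ci/\eps$ dyadic radii.
\end{proof}

A bounded convex domain is locally the region above a convex graph. A continuous piecewise affine function is a difference of convex functions. So Proposition A.1 applies to bounded convex domains and Lipschitz polyhedra, as well as to $C^1$-domains.

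\end{document}
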